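# A presentation of optimal width for the Clifford+T and Clifford+CS groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider ancilla-free quantum circuits over the Clifford+T or the Clifford+CS gate set. We show that two circuits are related by identities on at most three qubits exactly when they have the same matrix and their numbers of T gates (respectively CS gates) have the same parity. One further identity, on four qubits, therefore gives a complete set of relations for every number of qubits, and four cannot be lowered.

The proof rests on a presentation for $U_n(\mathbb Z[1/\sqrt2,i])$, which we compute for all $n$ from an action on a simply connected complex of frames. The diagonal matrices act on the special unitary group by conjugation, and this action lets us pass to determinant one.

## 1 Introduction

Let $\omega=e^{i\pi/4}$, let $X,Y,Z$ be the Pauli matrices, and put
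$$H=\tfrac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix},\quad K=\omega^{-1}H,\quad S=\operatorname{diag}(1,i),\quad T=\operatorname{diag}(1,\omega),$$
$$CZ=\operatorname{diag}(1,1,1,-1),\qquad CS=\operatorname{diag}(1,1,1,i).$$
The *Clifford+T* gates are $\omega,H,T,CZ$ and the *Clifford+CS* gates are $i,K,S,CS$. A *circuit* on $q$ wires is a word in the gates of one set, placed on arbitrary wires, where gates on disjoint sets of wires commute. An *identity of width* $r$ is an equation between two circuits on $r$ wires with the same matrix. It may be applied to any $r$ wires of a larger circuit. A set of identities is *complete* if it relates any two circuits with the same matrix.

The *parity* of a circuit is its number of $T$ gates, or of $CS$ gates, modulo two. On three wires these gates have determinant $-1$ and all others have determinant $1$. So identities of width at most three preserve parity, and every three-wire circuit for $CCZ=\operatorname{diag}(1,\dots,1,-1)$ is odd. Fix such a circuit, and let $CX_{41}$ be a circuit that adds the fourth bit to the first. The identity
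$$CX_{41}\;CCZ_{123}\;CX_{41}=CCZ_{123}\;CCZ_{423}\tag{Q}$$
has width four and changes parity.

Complete sets of identities were found by Bian and Selinger for Clifford+T on two wires [5] and for Clifford+CS on three wires [6]. With arbitrary phase gates, Clément, Delorme and Perdrix [10] showed that identities of unbounded width are necessary. Clément [9] has given a complete set for real Clifford+CH circuits, also of unbounded width, and lists Clifford+CS among the open cases. In [19] it is shown that Clifford+T needs an identity of width at least four, and it is asked whether four is enough. We answer this for both gate sets.

**Theorem 1.** *For either gate set and any number of wires, the following hold.*

1. *Two circuits are related by identities of width at most three if and only if they have the same matrix and the same parity.*
2. *The identities of width at most three, together with* (Q), *are complete. On four or more wires they are not complete without it.*

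A relation of width four plays a similar role for the finite CNOT-dihedral groups [1].

Let $\mathbb D=\mathbb Z[1/\sqrt2,i]$ and let $U_n$ be the group of unitary $n\times n$ matrices over $\mathbb D$. Giles and Selinger [12] found generators for $U_n$, and Greylyn [13] gave a presentation for $U_4$. Bian and Selinger [5] identify the lack of a presentation for larger $n$ as the main obstacle to treating three qubits. Our second theorem supplies one.

Let $M_n$ be the group of monomial matrices whose nonzero entries are powers of $\omega$. Write $\omega_j$ for the matrix that multiplies the $j$th coordinate by $\omega$, and $X_{jk}$ for a transposition of coordinates. Let $H$ act on the first two coordinates.

**Theorem 2.** *For $n\ge2$ the group $U_n$ is the quotient of $M_n*\langle H\rangle$ by the following relations, where any that involve an index greater than $n$ are omitted.*
$$H\text{ commutes with }\omega_1\omega_2,\ \omega_3\text{ and }X_{j,j+1}\ (j\ge3)\tag{E1}$$
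$$HX_{12}=\omega_2^4H\tag{E2}$$
$$H^2=1\tag{E3}$$
$$(\omega_2^2H)^3=\omega_1\omega_2\tag{F3}$$
$$(H_{12}H_{34})^2=1\tag{F4}$$
$$(H_{12}H_{34}H_{13}H_{24})^2=1\tag{F8}$$
$$(t_\pm X_{23})^4=1\tag{F20}$$
*Here $H_{jk}$ is the conjugate of $H$ by any permutation taking $1,2$ to $j,k$, and*
$$t_\pm=L\,\bigl(\omega_1^4\;X_{25}\;\omega_4^{\pm1}H_{34}\,\omega_4^{\mp1}\bigr)\,L,\qquad L=H_{12}H_{34}.$$

For $n=4$ this is a form of Greylyn's theorem. The two relations (F20) are new.

Finitely many identities of width at most three imply all the others. For Clifford+CS on three or more wires, one can take the explicit list of [6] on each triple of wires. For Clifford+T the three-wire group has index four in $U_8$ by [12], so a list follows from Theorem 2 by the Reidemeister–Schreier procedure. We have not tried to shorten that list.

Our approach is the one used by Tawn [17] for the pure Hilden group, following Hatcher–Thurston [14], Laudenbach [15] and Wajnryb [18]. Cut systems are replaced by orthonormal frames, and the framed pure braid group by $M_n$. As in [17], we also use the conjugation action of a larger group on the subgroup that we want to present.

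Section 2 gives the method and Section 3 the complex. Theorem 2 is deduced in Section 4. In Section 5 we pass to determinant one, in Section 6 we show that the Schur multipliers vanish, and in Section 7 we prove Theorem 1. The proof that the complex is simply connected is left to Sections 8 and 9.

## 2 The method

We need only a special case of [17, §2]; see also [8]. Suppose that $G$ acts on a simple graph, transitively on vertices and on oriented edges. Let $F_0$ be a vertex with stabiliser $M$, and let $r\in G$ be an involution such that $rF_0$ is adjacent to $F_0$. A word $m_0rm_1r\cdots rm_k$ with $m_j\in M$ *traces* the path $F_0,\ m_0rF_0,\ m_0rm_1rF_0,\dots$. There are three sets of relations.

- $R_1$: for each $e$ in a generating set of the edge stabiliser $M\cap rMr^{-1}$, the relation expressing $rer^{-1}$ as an element of $M$.
- $R_2$: the relation $r^2=1$.
- $R_3$: a chosen set of words that equal $1$ in $G$.

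**Theorem 3.** *Attach a disc along each $G$-translate of each loop traced by a word of $R_3$. If the resulting complex is connected and simply connected, then $G=\langle M,r\mid R_1,R_2,R_3\rangle$.*

*Proof.* Let $\tilde G$ be the presented group. Joining $gM$ to $grM$ makes $\tilde G/M$ a connected graph that maps to the given one. By $R_1$ and $R_2$ the neighbours of $M$ are the cosets $mrM$, and these depend only on $m$ modulo the edge stabiliser. So the map is a covering. By $R_3$ the discs lift. Hence the covering is a bijection, and so is $\tilde G\to G$. ∎

## 3 The complex

A *frame* is the set of lines $\mathbb Df_1,\dots,\mathbb Df_n$ spanned by an orthonormal basis of $\mathbb D^n$. A *move* replaces two of these lines, $\mathbb Df$ and $\mathbb Df'$, by the lines spanned by $(f\pm\omega^af')/\sqrt2$. There are four moves on each pair, given by $a=0,1,2,3$. The inverse of a move is a move.

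**Definition 4.** The vertices of $\mathcal F_n$ are the frames, and its edges are the moves. The basepoint is the standard frame $F_0$. Faces are attached along the $U_n$-translates of the loops traced by (F3), (F4), (F8) and (F20), with $r=H$. We call them triangles, squares, octagons and 20-gons.

For this to make sense the relations must hold in $U_n$. The relations (F3) and (F4) are immediate, and (F8) holds because $H_{12}H_{34}=I\otimes H$ and $H_{13}H_{24}=H\otimes I$.

The relations (F20) come from the symmetric group $S_6$. Fix a sign and put $\eta=\sqrt2\mp i$, so that $|\eta|^2=3$. Identify $\mathbb C^5$ with the hyperplane $\sum y_j=0$ of $\mathbb C^6$ by the orthonormal basis
$$\begin{aligned}
e_1&=\tfrac12(1,-1,-1,1,0,0),& e_4&=\tfrac1{2\eta}(1,1,1,1,-2,-2),\\
e_2&=\tfrac12(-1,1,-1,1,0,0),& e_5&=\tfrac1{\sqrt2}(0,0,0,0,1,-1),\\
e_3&=\tfrac12(-1,-1,1,1,0,0).
\end{aligned}\tag{1}$$
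Then $X_{23}$ is the permutation $(23)$ of the six coordinates. The matrix $t_\pm$ negates $e_1+e_2$, interchanges $(e_1-e_2)/\sqrt2$ with $e_5$, and acts on $e_3,e_4$ by
$$HT^{\pm1}HT^{\mp1}H=\tfrac12\begin{pmatrix}1&\bar\eta\\ \eta&-1\end{pmatrix}.$$
The permutation $(15)(26)(34)$ does the same, so it equals $t_\pm$. Its product with $(23)$ has order four, which gives (F20).

**Theorem 5.** *The complex $\mathcal F_n$ is connected and simply connected.*

We assume this until Section 8.

## 4 Vertex stabiliser and edge orbits

Put $\delta=1-\omega$. It generates the only prime of $\mathbb Z[\omega]$ above $2$, and the residue field is $\mathbb F_2$. Let $\nu$ be its valuation, so that $\nu(\sqrt2)=2$ and $\nu(2)=4$. Complex conjugation preserves $\nu$, and real elements have even valuation.

**Proposition 6.** *The action of $U_n$ on frames is transitive, and the stabiliser of $F_0$ is $M_n$.*

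*Proof.* An orthonormal basis is the list of columns of an element of $U_n$. If $z\in\mathbb D$ and $|z|=1$, then $\nu(z)=0$, so $z\in\mathbb Z[\omega]$. All Galois conjugates of $z$ have modulus one, so $z$ is a power of $\omega$. ∎

**Proposition 7.** *There is one orbit of oriented edges. The stabiliser of $(F_0,HF_0)$ is generated by $\omega_1\omega_2$, $\omega_2^4$, $X_{12}$, $\omega_3$ and the $X_{j,j+1}$ with $j\ge3$.*

*Proof.* Every neighbour of $F_0$ has the form $mHF_0$ with $m\in M_n$. A monomial matrix fixes $HF_0$ exactly when it preserves $\{1,2\}$ and its two nonzero entries there have ratio $\pm1$. ∎

*Proof of Theorem 2.* Apply Theorem 3. The relation $R_2$ is (E3). Given this, the $R_1$ relations are (E1) and (E2). The remaining relations are $R_3$. ∎

## 5 Action of the diagonal group

In Sections 5–7 we treat both gate sets together. Put $(\zeta,h)=(\omega,H)$ for Clifford+T and $(\zeta,h)=(i,K)$ for Clifford+CS. The ring is now $\mathbb D=\mathbb Z[1/2,\zeta]$, and $U_n$, $M_n$, $\zeta_j$ and $h_{jk}$ are defined accordingly. Let $SU_n$ be the subgroup of determinant one, and let $\Delta=\langle\zeta_1,\dots,\zeta_n\rangle$.

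We present $M_n$ as a wreath product on the generators $\zeta_j$ and $X_{j,j+1}$. Each relation then involves at most two of the $X_{j,j+1}$. It either gives the order of a generator or says that some word conjugates one generator to another.

**Proposition 8.** *The group $U_n$ is obtained from $M_n*_{M_2}U_2$ by imposing the following relations.*

- *$U_2$ commutes with $\zeta_3$ and with $X_{j,j+1}$ for $j\ge3$.*
- *$h_{12}$ commutes with $h_{34}$.*
- *$h_{12}h_{34}$ commutes with $h_{13}h_{24}$.*
- *If $\zeta=\omega$, the relations* (F20).

*Proof.* For $\zeta=\omega$ this follows from Theorem 2. For $\zeta=i$ it restates the main theorem of Bian–Selinger [4]. Their generators are $\zeta_j$, $X_{jk}$ and $K_{jk}$. Their relations consist of relations between monomial generators, relations on a single pair of indices, the commutation of generators with disjoint indices, the rules by which $X_{jk}$ permutes indices, and the third relation above on any four indices. Each follows from ours after conjugating by a permutation. ∎

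For a pair $e$ of coordinates, let $V_e$ be the copy of $SU_2$ acting on them.

**Lemma 9.**

1. *The conjugates of $\zeta_1$ generate $U_n$, and $[U_n,U_n]=SU_n$.*
2. *For any connected graph on the coordinates, the groups $V_e$ along its edges generate $SU_n$.*
3. *The group $SU_n$ is perfect for $n\ge3$.*

*Proof.* (1) We have $X=hZh^{-1}$. If $\zeta=\omega$, then $H$ is the reflection in the unit vector $\frac12(i(\omega-1),1+\omega)\in\mathbb D^2$, so it too is conjugate to $Z$ in $U_2$. If $\zeta=i$, then $iK=S(KSK^{-1})S$. This proves the first claim, and the second follows by taking determinants.

(2) The group $\Gamma$ generated by the $V_e$ is normalised by $\Delta$ and contains $\Delta\cap SU_n$. The group $\Gamma\Delta$ contains a copy of $U_2$ along every edge, so it is $U_n$. Hence $\Gamma=SU_n$.

(3) Each $V_e$ is the commutator subgroup of a copy of $U_2$ embedded in $SU_n$ by $g\mapsto g\oplus\det(g)^{-1}$. ∎

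The next statement is of Curtis–Tits–Phan type. Write $V_j=V_{\{j,j+1\}}$. Call the groups $\langle V_j,V_l\rangle$, and the group $\langle V_1,V_2,V_3,V_4\rangle$, *small*.

**Proposition 10.** *Let $n\ge5$. Homomorphisms from $V_1,\dots,V_{n-1}$ to a group $E$ extend to $SU_n$ provided that they extend to each small group.*

*Proof.* We may take $E$ to be the free product of the $V_j$ modulo the relations that hold in small groups. Since $\Delta$ normalises each $V_j$, it acts on $E$.

The group $\Delta_0=\Delta\cap SU_n$ is the direct product of the cyclic groups generated by $\zeta_j\zeta_{j+1}^{-1}\in V_j$. These elements commute in $E$, so they define a homomorphism $\lambda\colon\Delta_0\to E$ whose image is fixed by $\Delta$. Conjugation by $\lambda(d)$ agrees with the action of $d$, because this can be checked in the groups $\langle V_j,V_l\rangle$. So the pairs $(\lambda(d),d^{-1})$ form a central subgroup of $E\rtimes\Delta$ that meets $E$ trivially. Let $\hat E\supseteq E$ be the quotient by this subgroup.

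For each small group $P$, the map $P\to E$ agrees with $\lambda$ on $P\cap\Delta$. It therefore extends to $P\Delta\to\hat E$. Every relation in Proposition 8 takes place in one of the groups $P\Delta$. We thus obtain $\psi\colon U_n\to\hat E$, which agrees with these maps on $\Delta$, on each $X_{j,j+1}$ and on $h_{12}$.

Inside $\langle V_j,V_{j+1}\rangle\Delta$, a word in $X_{j,j+1}$ and $X_{j+1,j+2}$ conjugates $h_{j,j+1}$ to $h_{j+1,j+2}$. By induction $\psi$ agrees with the given map on every $V_j\Delta$. Its restriction to $SU_n$ is the required extension. ∎

## 6 Central extensions

We use the commutator pairing of Steinberg and Milnor [16]. Recall that $H_2(G;\mathbb Z)=0$ if and only if every central extension of $G$ by $\mathbb C^\times$ splits.

**Proposition 11.** *For $n\ge2$ we have $H_2(U_n;\mathbb Z)=0$.*

*Proof.* Take a central extension by $\mathbb C^\times$. For commuting $g,g'\in U_n$, let $\{g,g'\}$ be the commutator of their lifts. This is multiplicative in each variable and invariant under simultaneous conjugation.

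Put $c=\{\zeta_1,\zeta_2\}$. The character $\chi=\{\zeta_1\zeta_2,\cdot\}$ of $U_2$ takes the values $c^{-1}$ and $c$ on the conjugate elements $\zeta_1$ and $\zeta_2$. So $c^2=1$. As $X_{12}$ is conjugate to an even power of $\zeta_2$, we get $\chi(X_{12})=1$.

Now let $a$ lift $\zeta_1$ and let $x$ lift $X_{12}$. Since $x^2$ is central, conjugation by $x$ interchanges $a$ and $xax^{-1}$. This gives $\chi(X_{12})=c^{\pm1}$, so $c=1$. Together with Lemma 9(1), it follows that the pairing is trivial on:

- two diagonal matrices;
- two matrices supported on disjoint sets of coordinates;
- $\zeta_1\zeta_2$ and any element of $U_2$;
- $I\otimes g$ and $g'\otimes I$ in $U_4$.

Choose $a$ to have the same order as $\zeta_1$. It commutes with all lifts of $\langle\zeta_1\rangle\times U_{n-1}$, which is the centraliser of each nontrivial power of $\zeta_1$. So every conjugate of such a power has a *preferred lift*, and conjugation permutes the preferred lifts. Any relation saying that a word conjugates one such element to another then holds for the preferred lifts. In particular they split the extension over $M_n$.

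Suppose that $\zeta=i$. The group $U_2$ has order at least $96$, since it contains $M_2$ with index at least three. It is generated by $s=S$ and $v=KSK^{-1}$, which satisfy $s^4=1$ and $svs=vsv$. By Coxeter [11] these relations define a group of order $96$, so they present $U_2$. They hold for the preferred lifts, and the resulting splitting over $U_2$ agrees with the previous one on $M_2$. The relations of Proposition 8 lift because the pairings listed above are trivial.

Suppose that $\zeta=\omega$, and give $H$ its preferred lift. Then (E1), (E2), (E3), (F4) and (F8) lift. The word $t_\pm$ lifts to an involution. So (F20) says that $t_\pm X_{23}t_\pm$ conjugates $X_{23}$ to itself, and it also lifts.

It remains to consider (F3). Let $s$, $\tilde H$ and $z$ be the lifts of $\omega_2^2$, $H$ and $\omega_1\omega_2$. Then $(s\tilde H)^3=bz$ for some $b\in\mathbb C^\times$. Inverting gives
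$$(s^{-1}\tilde H)^3=b^{-1}z^{-1}.$$
The matrix $XZ$ interchanges the two coordinate lines, and also the two eigenlines of $H$. Since $z$ commutes with all lifts of $U_2$, conjugation by $XZ$ sends $s$ to $z^2s^{-1}$ and $\tilde H$ to $z^4\tilde H$. As $z^8=1$, this gives
$$(s^{-1}\tilde H)^3=bz^{-1}.$$
Hence $b^2=1$. Replacing $\tilde H$ by $b\tilde H$ corrects (F3). It does not affect the other relations, each of which contains $H$ an even number of times. ∎

**Proposition 12.** *For $n\ge6$ we have $H_2(SU_n;\mathbb Z)=0$.*

*Proof.* Take a central extension of $SU_n$ by $\mathbb C^\times$. The stabiliser of a standard basis vector is a copy of $SU_{n-1}$, and it lies in a copy of $U_{n-1}$ inside $SU_n$. So the extension splits over it. Two of these splittings agree on their common domain, which is the perfect group $SU_{n-2}$. Every small group fixes some basis vector, so Proposition 10 gives a splitting over $SU_n$. ∎

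## 7 The circuit relations

For a set $W$ of wires, let $SU(W)$ be the copy of $SU_{2^{|W|}}$ acting on them. We abbreviate $SU(\{l\})$ to $SU(l)$. The basis vectors are indexed by the vertices of a cube, with one direction for each wire.

**Lemma 13.** *Every element of $SU(W)$ is the matrix of a circuit on $W$.*

*Proof.* For Clifford+T this is the ancilla-free case of the theorem of Giles–Selinger [12]. For Clifford+CS (compare [2]) we use the commutator construction of [3].

The one-wire gates generate $U_2$, and so do the conjugates of $S$. Conjugates of $CS$ therefore generate every element of $U_2$ with one control, of either polarity. Moreover $[SU_2,U_2]=SU_2$, since the quotient of $U_2$ by the left side is central-by-cyclic and hence abelian. Taking commutators adds controls one at a time and produces $V_e$ for every edge $e$ of the cube. Now apply Lemma 9(2). ∎

Let $d_{lm}$ be the two-wire gate, $CZ$ or $CS$, on the wires $l$ and $m$.

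**Lemma 14.**

1. *The group $SU(\{l,m\})$ is generated by $SU(l)$, $SU(m)$ and $d_{lm}SU(m)d_{lm}^{-1}$.*
2. *If $|W|\ge2$, then $SU(W)$ is generated by the $SU(\{l,m\})$ with $l,m\in W$.*

*Proof.* In each part let $\Gamma$ be the subgroup generated. It is enough to show that every gate normalises $\Gamma$. The group of all circuits modulo $\Gamma$ is then generated by diagonal gates, so it is abelian, and Lemmas 13 and 9(3) finish the proof. Diagonal one-wire gates normalise $\Gamma$, and hence so do all one-wire operators.

(1) Put $d=d_{lm}$. Take the commutator of $d$ with $iH$ on wire $m$ if $d=CZ$, and with $iX$ on wire $m$ if $d=CS$. The result lies in $\Gamma$ and is a controlled $\pm iY$ or $\pm iZ$. Up to one-wire operators this is $CZ$. So $CZ$ normalises $\Gamma$, and therefore so does the swap of the two wires. It follows that $dSU(l)d^{-1}\subseteq\Gamma$. As $d^2$ is $1$ or $CZ$, the gate $d$ normalises $\Gamma$.

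(2) We need only consider the effect of $d_{lm'}$ on $SU(\{l,m\})$ with $m\ne m'$. It conjugates $SU(l)$ into $SU(\{l,m'\})$, and it commutes with the other generators in (1). ∎

Let $G$ be the set of circuits on $q$ wires modulo identities of width at most three. It is a group because the gates have finite order. Let $G^+$ be its even subgroup. We will prove by induction on $q\ge3$ that
$$G^+\longrightarrow SU_{2^q}\quad\text{is an isomorphism.}\tag{2}$$
For $q=3$ this follows from Lemma 13, so let $q\ge4$. By induction there are homomorphisms $\iota\colon SU(W)\to G^+$ for all proper subsets $W$ of the wires, compatible with inclusions.

Fix a wire $j$, and let $W_j$ be the set of the other wires. For $g\in SU(W_j)$ and $a\in\{0,1\}$, let $c_a(g)$ be the operator that applies $g$ when wire $j$ has the value $a$. These operators generate
$$P_j\cong SU(W_j)\times SU(W_j).$$
Let $A_a\subseteq G^+$ be generated by the elements $\iota c_a(g)$, where $g\in SU(\{l,m\})$ and $l,m\in W_j$.

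**Lemma 15.** *The groups $A_0$ and $A_1$ commute.*

*Proof.* Consider generators coming from pairs $\{l,m\}$ and $\{l',m'\}$. If the pairs are equal, the commutation is an identity of width three. Otherwise we may assume that $m\notin\{l',m'\}$ and $m'\notin\{l,m\}$, where possibly $l=l'$. By Lemma 14(1) it is enough to show that each of
$$\iota c_0(u),\qquad d_{lm}^{\,e}\,\iota c_0(g)\,d_{lm}^{-e}\qquad(u\in SU(l),\ g\in SU(m),\ e\in\{0,1\})$$
commutes with each of
$$\iota c_1(u'),\qquad d_{l'm'}^{\,e'}\,\iota c_1(g')\,d_{l'm'}^{-e'}\qquad(u'\in SU(l'),\ g'\in SU(m'),\ e'\in\{0,1\}).$$
If $l=l'$ and one of the two elements is of the first kind, then only three wires are involved. In every other case each factor of one element commutes with each factor of the other. Indeed, two such factors either occupy disjoint wires, or are commuting operators on at most three wires. ∎

The next argument is close to Bridson's treatment of direct powers of superperfect groups [7].

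**Proposition 16.** *There are homomorphisms $\phi_j\colon P_j\to G^+$ that are right inverse to evaluation and extend $\iota$ on $SU(W_j)$. For $j\ne l$, the maps $\phi_j$ and $\phi_l$ agree on the group $P_{jl}\cong SU(W_j\cap W_l)^4$ of operators controlled by both wires.*

*Proof.* The group $A=A_0A_1$ is generated by copies of $SU_4$, so it is perfect. It maps onto $P_j$ by Lemma 14(2). For $g$ on two wires we have $\iota(g)=\iota c_0(g)\,\iota c_1(g)$. By Lemmas 14(2) and 15, it follows that $A=\iota(SU(W_j))\,A_1$.

Suppose that $\iota(g)a_1$, with $a_1\in A_1$, has trivial matrix. Giving wire $j$ the value $0$ shows that $g=1$. So the kernel of $A\to P_j$ lies in $A_1$. By symmetry it lies in $A_0$, and hence it is central. Now $H_2(P_j)=0$ by Proposition 12 and the Künneth formula, since $2^{q-1}\ge8$. A perfect central extension of such a group is an isomorphism. Let $\phi_j$ be its inverse.

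Since $SU(W_j\cap W_l)$ is perfect, Lemma 14(2) shows that $P_{jl}$ is generated by two-wire operators controlled by $j$ alone or by $l$ alone. On these both $\phi_j$ and $\phi_l$ equal $\iota$. ∎

*Proof of Theorem 1.* Let $e$ be an edge of the cube. Then $V_e\subseteq P_j$ for every $j$ other than the direction of $e$. By Proposition 16 the maps $\phi_j$ restrict to a single homomorphism $\phi_e\colon V_e\to G^+$.

Order the vertices of the cube by the reflected Gray code. Consecutive vertices are adjacent, and the first four edges of this path use only three directions. As $q\ge4$, every small group lies in some $P_j$. Proposition 10 gives a homomorphism $\phi\colon SU_{2^q}\to G^+$ that equals $\phi_e$ along the path. It is right inverse to evaluation.

We claim that $\phi$ equals $\phi_e$ on every edge. If this holds on three sides of a square, then it holds on the fourth, because the three groups $V_e$ generate the $SU_4$ of that square and this lies in some $P_j$. The Gray path consists of Gray paths in two opposite faces and one edge between them. By induction on dimension the claim spreads to both faces, and then to all the edges between them.

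By Lemma 9(2), $\phi$ therefore extends every $\phi_j$. So its image contains every even circuit on three wires.

These circuits generate $G^+$. To see this, fix an odd gate $o$. By Schreier's lemma $G^+$ is generated by the elements $g$, $ogo^{-1}$, $o'o^{-1}$ and $oo'$, where $g$ is an even gate and $o'$ is an odd gate. Each occupies at most three wires unless its two gates lie on disjoint pairs. In that case $ogo^{-1}=g$, and the last two words can be split by inserting $o''^{-1}o''$, where $o''$ is a $CS$ gate meeting both pairs.

Thus $\phi$ is onto, which proves (2) and part (1) of the theorem. For $q\ge4$ the kernel of evaluation on $G$ now has order two. Its nontrivial element is the quotient of the two sides of (Q). This proves part (2). ∎

## 8 Simple connectivity of $\mathcal F_n$

We return to $\mathbb D=\mathbb Z[1/\sqrt2,i]$ and prove Theorem 5. The descending moves below are those of the synthesis algorithm in [12], and the use of peak reduction follows [13] and [4].

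Congruences are taken in the valuation ring $\mathcal O$ of $\nu$ in $\mathbb Q(\omega)$. An element of $\mathcal O$ is *odd* if it is a unit and *even* otherwise. Put $\theta=\sqrt2-i$. Then $|\theta|^2=3$ and $\theta-1=\sqrt2\,\delta$.

**Lemma 17.** *Every odd $u$ is congruent to a power of $\omega$ modulo $\delta^3$, and to $\omega^a\theta^{\epsilon(u)}$ modulo $\delta^5$ for a unique $\epsilon(u)\in\{0,1\}$. The map $\epsilon$ is a homomorphism to $\mathbb Z/2$ and depends only on $u$ modulo $\delta^4$. Moreover*
$$|u|^2\equiv1+2\epsilon(u)\pmod{\delta^6}.$$

*Proof.* The unit groups modulo $\delta^3$ and $\delta^5$ have orders $4$ and $16$, and in them $\omega$ has orders $4$ and $8$. The element $\theta$ is not a power of $\omega$ modulo $\delta^5$, because $\nu(3-1)=4$. The kernel of reduction from $\delta^5$ to $\delta^4$ is generated by $-1$. Finally, a congruence modulo $\delta^5$ between real elements holds modulo $\delta^6$. ∎

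Let $v$ be the last standard basis vector. Its *coordinates* in a frame $F$ are the numbers $v_j=\langle v,f_j\rangle$, each defined up to a power of $\omega$. The *depth* of $F$ is $k=-\min_j\nu(v_j)$. The lines attaining the minimum are its *top lines*, and we let $m$ be their number. The *complexity* of $F$ is $(k,m)$, ordered lexicographically.

Let $\sigma$ be the automorphism $\omega\mapsto-\omega$. For $v_j\ne0$, the number $|v_j|^2|\sigma v_j|^2$ is the field norm of $v_j$, so it is at least $2^{\nu(v_j)}$. The Cauchy–Schwarz inequality gives
$$\sum_{v_j\ne0}2^{\nu(v_j)/2}\le1.\tag{3}$$
So $k\ge0$, with equality exactly when $\mathbb Dv\in F$. If $k>0$, put $u_j=\delta^kv_j$. Then $\sum|u_j|^2=|\delta|^{2k}$, and reducing modulo $\delta$ shows that $m$ is even.

**Lemma 18.** *Let $x$ and $y$ be the coordinates on two lines, and suppose that $\ell=\min(\nu(x),\nu(y))$ is finite.*

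1. *If $\nu(x)\ne\nu(y)$, then every move on these lines gives two coordinates of valuation $\ell-2$.*
2. *If $\nu(x)=\nu(y)$, then one move, the* descent, *gives two coordinates of valuation greater than $\ell$. A second move gives two of valuation $\ell$, and these two moves are sides of a triangle. The other two moves give coordinates of valuation $\ell-1$.*

*Proof.* The new coordinates are $(x\pm\omega^{-a}y)/\sqrt2$, which gives (1). In (2), Lemma 17 lets us arrange that $\nu(x-y)\ge\ell+3$. The three cases are then $a=0$, $a=2$ and $a$ odd. ∎

Write $F_{ab}$ for the descent of $F$ on the top lines $a,b$, and $F_{ab|cd}$ for the result of two descents on disjoint pairs. Any two moves on disjoint pairs span a square, so their order does not affect the homotopy class of the path. All homotopies fix endpoints. A frame is *shallow* if its depth is less than that of $F$, and a path is shallow if all of its frames are.

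**Proposition 19.** *Suppose that $F$ has exactly four top lines. For any two ways $\mu,\mu'$ of dividing them into pairs, the path $F_\mu\to F\to F_{\mu'}$ is homotopic to a shallow path.*

This is proved in Section 9.

*Proof of Theorem 5.* We use induction on $n$, the case $n=1$ being trivial. The frames of depth zero carry a copy of $\mathcal F_{n-1}$, and descents join every frame to this copy. So $\mathcal F_n$ is connected. It is now enough to show that a loop at $F_0$ whose greatest complexity is $(k,m)$, with $k>0$, is homotopic to a loop of smaller greatest complexity.

Let $F$ be a frame of complexity $(k,m)$ on the loop, and let $F'$ be adjacent to it on the loop. By Lemma 18(1), the move between them involves either two top lines of $F$ or none.

Suppose that $F'$ also has complexity $(k,m)$. If the move involves two top lines, replace it by the other two sides of the triangle in Lemma 18(2). If it involves none, then $F$ and $F'$ have the same top lines. Choose two of them and use a square to replace the edge by $F,F_{ab},F'_{ab},F'$.

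After these changes each frame of complexity $(k,m)$ occurs in a subpath $F_{ab},F,F_{cd}$. Write $ab\sim cd$ if this subpath is homotopic to one of smaller complexity. This is an equivalence relation on pairs of top lines, and disjoint pairs are equivalent by a square. If $m=2$ there is only one pair. If $m\ge6$, any two overlapping pairs are disjoint from a third. If $m=4$, Proposition 19 shows that all pairs are equivalent. So each of these subpaths can be lowered. ∎

## 9 Frames with four top lines

It remains to prove Proposition 19. Call $F$ *good* if the conclusion holds. Number its top lines $1,2,3,4$ and put $\epsilon_j=\epsilon(u_j)$. A frame is shallow exactly when all the coordinates of $u=\delta^kv$ in it are even. Once unit vectors $f_j$ have been chosen, we translate by an element of $U_n$ and regard $F$ as $F_0$.

**Lemma 20.** *If $\epsilon_1+\epsilon_2+\epsilon_3+\epsilon_4$ is even, then $F$ is good.*

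*Proof.* Choose the $f_j$ so that $u_j\equiv\theta^{\epsilon_j}$ modulo $\delta^5$. Put $L'=H_{13}H_{24}$. Then $LF=F_{12|34}$ and $L'F=F_{13|24}$.

The sum of the four $u_j$ is congruent to $4$, $2+2\theta$ or $4\theta$, so it is divisible by $\delta^5$. Changing two signs does not affect this. The four new coordinates in $LL'F$ are $(u_1\pm u_2\pm u_3\pm u_4)/2$ with an even number of minus signs, so $LL'F$ is shallow.

The octagon joins $LF$ to $L'F$ through $LL'F$. Each of the two intermediate frames is made of lines from its two neighbours, so this path is shallow. The numbering of the top lines was arbitrary, so $F$ is good. ∎

From now on assume that $\epsilon_1=\epsilon_2=\epsilon_3\ne\epsilon_4$. The lines $1,2,3$ play symmetric roles, so it suffices to treat one pair $\mu\ne\mu'$.

If a descent on two lines other than the top lines takes $F$ to a good frame, then squares show that $F$ is good. We may therefore assume that at most one $u_j$ has each of the valuations $1$, $2$ and $3$.

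By (3) we have $k\ge4$, so $\sum_j|u_j|^2\equiv0$ modulo $4$. By Lemma 17 the top lines contribute $2$ modulo $\delta^6$ to this sum. Hence no coordinate has valuation $1$, and exactly one, say $u_5$, has valuation $2$.

**Lemma 21.** *If some coordinate $u_6$ has valuation $3$, then $F$ is good.*

*Proof.* A move on the lines $5,6$ gives the odd coordinates
$$\frac{u_5}{\sqrt2}\Bigl(1\pm\omega^a\frac{u_6}{u_5}\Bigr).$$
These are congruent modulo $\delta^5$, so they have the same value of $\epsilon$. As $a$ varies, $1+\omega^au_6/u_5$ takes every value modulo $\delta^4$ that is congruent to $\omega$ modulo $\delta^2$. These values include $\omega$ and $\omega\theta$. So we can choose the move to give a frame $F^*$ with six top lines, with $F^*_{56}=F$, and with
$$\epsilon_1=\epsilon_2=\epsilon_3\ne\epsilon_4=\epsilon_5=\epsilon_6.$$

Consider the pairings
$$12|34|56,\qquad15|26|34,\qquad14|26|35,\qquad14|23|56.$$
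Consecutive pairings $\mu,\mu'$ share a pair, and the sum of $\epsilon$ over the other four lines is even. Apply Lemma 20 to the descent of $F^*$ on the shared pair. It shows that $F^*_\mu\to F^*\to F^*_{\mu'}$ is homotopic to a shallow path. The concatenation of these three paths is homotopic to $F_{12|34}\to F\to F_{14|23}$. ∎

**Lemma 22.** *If no coordinate has valuation $3$, then $F$ is good.*

*Proof.* We first normalise the coordinates. We have $|u_5|^2\equiv2$ modulo $4$, and the later coordinates contribute $0$. So
$$|u_1|^2+|u_2|^2+|u_3|^2+|u_4|^2\equiv2\pmod4.\tag{4}$$
Dividing $u$ by $u_1$ changes neither (4) nor any valuation. After doing so, choose the $f_j$ so that
$$(u_1,u_2,u_3,u_4)=(1,1,1,\theta)+2(\xi_1,\xi_2,\xi_3,\xi_4)$$
with all $\xi_j$ even. Put $\beta=\xi_1+\xi_2+\xi_3+\bar\theta\xi_4$, which is even. Then (4) says that $\beta+\bar\beta\equiv0$ modulo $2$.

If $\nu(\beta)=1$, then $\beta=\delta+\sqrt2\beta'$ with $\beta'\in\mathcal O$. As $\beta'+\bar\beta'$ is real and even, this would give $\beta+\bar\beta\equiv\sqrt2$ modulo $2$. Hence $\nu(\beta)\ge2$. Define
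$$\kappa_+=\tfrac12(u_1+u_2+u_3+\bar\theta u_4)=3+\beta,\qquad
\kappa_-=\tfrac12(u_1+u_2+u_3-\theta u_4)=\kappa_+-\sqrt2\,u_4.$$
Both $\kappa_+$ and $u_4$ are congruent to $1$ modulo $\delta^2$. So $\kappa_-/\kappa_+\equiv1-\sqrt2$ modulo $\delta^4$. Since $|1-\sqrt2|^2=3-2\sqrt2$, Lemma 17 gives $\epsilon(\kappa_+)\ne\epsilon(\kappa_-)$.

Choose the sign for which $\epsilon(\kappa_\pm)=\epsilon(u_5/\sqrt2)$, and write $t=t_\pm$ and $\eta=\sqrt2\mp i$. If the sign is negative, replace $f_4$ by $-f_4$. After multiplying $f_5$ by a power of $\omega$, we have in either case
$$\kappa:=\tfrac12(u_1+u_2+u_3+\bar\eta u_4)\equiv u_5/\sqrt2\pmod{\delta^5}.\tag{5}$$

Now use the model (1), and write $u_1e_1+\dots+u_5e_5=2(y_1,\dots,y_6)$. Then
$$\begin{aligned}
u_1&=y_1-y_2-y_3+y_4,& u_4&=-\eta(y_5+y_6),\\
u_2&=-y_1+y_2-y_3+y_4,& u_5&=\sqrt2(y_5-y_6),\\
u_3&=-y_1-y_2+y_3+y_4.
\end{aligned}\tag{6}$$
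The numbers
$$y_1-y_2=\tfrac12(u_1-u_2),\qquad y_2-y_3=\tfrac12(u_2-u_3),\qquad y_4-y_5=\tfrac12(\kappa-u_5/\sqrt2)$$
are even, the last by (5). The numbers $y_4-y_3=\frac12(u_1+u_2)$, $y_5-y_6$ and $y_5+y_6$ are odd. We conclude:

(∗) For $j\ne l$ the numbers $y_j\pm y_l$ lie in $\mathcal O$. They are odd exactly when just one of $j,l$ belongs to $\{4,5\}$.

Let $g\in\langle t,X_{23}\rangle\subset S_6$. The coordinates of $u$ in $gF$ are given by (6) with $y_j$ replaced by $y_{g(j)}$. This has two consequences.

*(a) The frame $gLF$ is shallow.* For $g=1$ its first five coordinates are $(u_1\pm u_2)/\sqrt2$, $(u_3\pm u_4)/\sqrt2$ and $u_5$. The first two and the last are $\sqrt2$ times differences of the $y_j$, so they are even. Also
$$u_3=(y_3+y_4)-(y_1+y_2),\qquad u_4=\eta\bigl((y_3+y_4)+(y_1+y_2)\bigr),$$
and $\eta\equiv1$ modulo $\delta^3$. So $u_3\pm u_4\equiv0$ modulo $\delta^3$. We have used only that all the $y_j\pm y_l$ lie in $\mathcal O$, so the same argument applies to every $g$.

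*(b) The frame $gF$ is shallow if $y_{g(5)}+y_{g(6)}$ is even.* By (6) its first four coordinates are congruent to this number modulo $\delta$, and the fifth is even.

Put $g_j=(tX_{23})^j$. The 20-gon is the union of four paths of length five, for $j=0,1,2,3$. The $j$th path runs from $g_jF$ through $g_jLF$ and $g_jtLF$ to $g_jtF=g_{j+1}F$. Each of its other two frames is made of lines from its two neighbours.

The permutations $g_1,g_2,g_3$ take $\{5,6\}$ to $\{1,2\}$, $\{4,5\}$ and $\{1,3\}$. By (∗) and (b), the frames $g_1F$, $g_2F$ and $g_3F$ are shallow. Together with (a), this shows that the 20-gon contains a shallow path from $LF$ to $g_3tLF=X_{23}LF$, and that its other four edges pass through $F$.

Finally, $LF$ and $X_{23}LF$ are shallow and are obtained from $F$ by moves on the pairs $12|34$ and $13|24$. So they are $F_{12|34}$ and $F_{13|24}$, and $F$ is good. ∎

Lemmas 20–22 prove Proposition 19. This completes the proofs of Theorems 5, 2 and 1.
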